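\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\pp}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fq}{\mathfrak q}

\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\newenvironment{pf}{\begin{proof}}{\end{proof}}

\title{Basis type divisors and a sharp Reider criterion in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

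\begin{document}

\maketitle

\begin{abstract}
Let $L$ be a nef line bundle on a smooth complex projective $n$-fold $X$. We show that $K_X+L$ is generated at a point $x$ if $L^d\cdot Z\geq a_1\cdots a_d$ for all $d$ and all $d$-dimensional subvarieties $Z$ through $x$, where $\sum 1/a_i<1$. This condition on the $a_i$ is optimal. We also give a criterion of the same kind for the separation of two points.
\end{abstract}

\section{Introduction}

The subject of this paper is Reider's criterion in higher dimension. Let $L$ be a nef line bundle on a smooth complex projective variety $X$. When $X$ is a surface, Reider \cite{Rei} showed that $x\in X$ is not a base point of $|K_X+L|$ if $L^2\geq 5$ and $L\cdot C\geq 2$ for every curve $C$ through $x$. The problem of finding the right lower bounds for the numbers $L^{\dim Z}\cdot Z$ in higher dimension goes back to Ein and Lazarsfeld \cite{EL}. Our first result gives a sharp answer.

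\begin{thm}\label{first}
Let $X$ be a smooth complex projective variety of dimension $n$, let $L$ be a nef line bundle on $X$, and let $x\in X$. Let $a_1,\dots,a_n$ be positive real numbers such that
\[
L^d\cdot Z\geq a_1a_2\cdots a_d
\]
for every $d\geq 1$ and every $d$-dimensional subvariety $Z\subseteq X$ through $x$. If
\[
\frac1{a_1}+\dots+\frac1{a_n}<1,
\]
then $x$ is not a base point of $|K_X+L|$.
\end{thm}

Conversely, for \emph{every} sequence of positive integers $a_1\leq\dots\leq a_n$ with $\sum 1/a_i\geq 1$, there is an example which satisfies the degree bounds and has $|K_X+L|=\emptyset$. See Proposition \ref{sharp}.

Let us compare this with earlier work. The criterion of Angehrn and Siu \cite{AS}, in the form given by Koll\'ar in Theorem 5.8 of \cite{Kol}, asks that $L^d\cdot Z>c_d^d$ with $\sum d/c_d\leq 1$. For nondecreasing $c_d$, Theorem \ref{first} shows that $\sum 1/c_d<1$ is already enough. Later refinements were mostly aimed at Fujita's conjecture that $K_X+mA$ is globally generated for $A$ ample and $m\geq n+1$. We mention the work of Kawamata \cite{Kaw} and Helmke \cite{Hel}, the bound of order $n\log\log n$ of Ghidelli and Lacini \cite{GL}, and the linear bound of Han \cite{Han}. The conjecture itself was proved in a recent preprint of OpenAI \cite{OAI}. It is the special case $L=mA$, $a_1=\dots=a_n=m$ of Theorem \ref{first}, and we claim no novelty for that case. Our proof does not use \cite{OAI}. The point of Theorem \ref{first} is that it determines how much positivity in high dimension makes up for a lack of it in low dimension. For instance, it allows curves of degree two through $x$, whatever the value of $n$.

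The same method applies to pairs of points, and it gives our second result.

\begin{thm}\label{second}
Let $X$ and $L$ be as above, and let $x\neq y$ be points of $X$. Let $a_1,\dots,a_n$ be positive real numbers with $\sum 1/a_i<1$. Assume that
\[
L^d\cdot Z\geq \Big(1+\frac1d\Big)^d a_1\cdots a_d
\]
for every $d\geq1$ and every $d$-dimensional subvariety $Z$ through $x$ or $y$. Then $|K_X+L|$ separates $x$ and $y$.
\end{thm}

Both results follow from statements on log canonical centers, namely Theorem \ref{center} in Section \ref{base} and Theorem \ref{twocenters} in Section \ref{points}. As usual, we cut down a center through $x$ until it is a point, and we measure the progress by a version of Helmke's deficit \cite{Hel}. The classical difficulty is that the center may be very singular at $x$. We avoid it by choosing no divisor until the last step. Instead we carry along all the basis type divisors, in the sense of Fujita and Odaka \cite{FO}, of a few linear systems. The deficit can then be estimated at a \emph{general} point of each center and specialized afterwards, in the spirit of \cite{AS}. The sharp constant comes from measuring it against the ideal $(u_1^{a_1},\dots,u_n^{a_n})$, for general local coordinates $u_i$, in place of the maximal ideal.

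The argument depends throughout on bases compatible with two filtrations at once, a tool which Abban and Zhuang \cite{AZ} used in the study of K-stability.

\section{Preliminaries}\label{prelim}

In this section, we fix the notation and state the standard results we need. We then introduce the families of divisors used in the rest of the paper.

From now on $X$ is a smooth complex projective variety of dimension $n\geq 1$. Subvarieties are closed, reduced and irreducible. By a \emph{valuation} we mean a positive multiple of $\ord_E$, where $E$ is a prime divisor over $X$. The log discrepancy of a valuation $v$ is denoted by $A(v)$, and its center is regarded as a subvariety of $X$.

Let $D$ be an effective $\Q$-divisor, $\fq$ a nonzero ideal, and $\beta\geq0$. The pair $(X,D+\beta\fq)$ is \emph{log canonical} (lc) at $z$ if
\[
A(v)\geq v(D)+\beta v(\fq)
\]
for every $v$ whose center contains $z$. If $(X,D)$ is lc at $z$, an \emph{lc center} through $z$ is the center of such a $v$ with $A(v)=v(D)$. In this case we set
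\[
\lct_z(D;\fq)=\inf_v\frac{A(v)-v(D)}{v(\fq)},
\]
where the center of $v$ contains $z$ and $v(\fq)>0$. When finite, this number is rational and is computed by a divisor on any log resolution. If $(X,D)$ is not lc at $z$, we set $\lct_z(D;\fq)=-\infty$. We use the same notation with an effective $\Q$-divisor in place of $\fq$.

We need the following three facts.

\begin{itemize}
\item[(A)] If $(X,D)$ is lc at $x$, then every irreducible component through $x$ of the intersection of two lc centers is an lc center. See Proposition 1.5 in \cite{Kaw}.

\item[(B)] Let $\mu\colon Y\to U$ be a proper birational morphism of smooth varieties. Let $\Theta$ be a $\Q$-divisor on $Y$ with simple normal crossing support, such that $\mu_*\Theta$ is effective and $-(K_Y+\Theta)$ is $\mu$-nef. Then the union of the components of $\Theta$ with coefficient at least one meets every fiber of $\mu$ in a connected set. This is the Koll\'ar--Shokurov connectedness theorem, see Theorem 5.48 in \cite{KM}.

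\item[(C)] When the divisors, the ideal and the point vary in an algebraic family, the thresholds above take finitely many values. This follows from generic simultaneous log resolution and noetherian induction. Moreover, for a family of nonzero ideals $\fc_\tau$ and points $z_\tau$, the function $\tau\mapsto\lct_{z_\tau}(0;\fc_\tau)$ is lower semicontinuous in the Zariski topology, see Section 9.5.D in \cite{Laz}. Hence the locus where it is smaller than a given number is closed.
\end{itemize}

Next, fix a very ample divisor $H$ on $X$. Given a subspace $V\subseteq H^0(X;mH)$ of dimension $N\geq1$, with $m\geq 1$, a \emph{basis type divisor} of $V$ is a $\Q$-divisor
\[
B=\frac1{mN}\sum_{i=1}^N\dv(s_i)\sim_\Q H,
\]
where $s_1,\dots,s_N$ is a basis of $V$.

\begin{defn}
A \emph{collection} is a finite, possibly empty, list $\cV$ of pairs $(V_j,t_j)$, where $0\neq V_j\subseteq H^0(X;m_jH)$ and $t_j\in\Q_{\geq0}$. A \emph{member} of $\cV$ is a sum $\sum t_jB_j$, where $B_j$ is a basis type divisor of $V_j$. We say that $\cV$ is \emph{lc at $z$} if $(X,D)$ is lc at $z$ for every member $D$. A subvariety $Z$ is a \emph{center} of $\cV$ if either $Z=X$, or $Z$ is the center of a valuation $v$ such that $v(D)\geq A(v)$ for some member $D$.
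\end{defn}

We write $\cV+(V,t)$ for the collection obtained by appending $(V,t)$. Every center of $\cV$ is a center of $\cV+(V,t)$.

A basis is \emph{compatible} with a filtration if each step of the filtration is spanned by some of the basis vectors. Any two filtrations of a finite dimensional vector space admit a common compatible basis, see Lemma 3.1 in \cite{AZ}. Now, a valuation $v$ filters $V$ by the subspaces $\{s: v(s)>\lambda\}$, and for any basis we have
\begin{equation}\label{maximal}
\sum_i v(s_i)=\int_0^\infty\#\{i: v(s_i)>\lambda\}\,d\lambda\leq\int_0^\infty\dim\{s\in V: v(s)>\lambda\}\,d\lambda.
\end{equation}
Equality holds for compatible bases, so that these maximize $v(B)$. Taking in each $V_j$ a basis compatible with two given valuations, we obtain the following.

\begin{lem}\label{two}
Let $D',D''$ be members of a collection $\cV$, and let $v',v''$ be valuations. There is a member $D$ with $v'(D)\geq v'(D')$ and $v''(D)\geq v''(D'')$.
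\end{lem}

Because of this, the centers of a collection can be cut down like those of a single divisor.

\begin{lem}\label{cut}
Let $\cV$ be lc at $x$, and let $Z$ be a positive dimensional center of $\cV$ through $x$. Let $V\subseteq H^0(X;mH)$ have dimension at least two and restrict injectively to $Z$. There is a largest $t\in\Q_{\geq0}$ such that $\cV+(V,t)$ is lc at $x$. For this $t$:
\begin{enumerate}
\item there are a member $D+tB$ of $\cV+(V,t)$ and a valuation $w$, whose center contains $x$, such that $w(D+tB)=A(w)$ and $w(B)>0$;
\item the collection $\cV+(V,t)$ has a center $Z'$ with $x\in Z'\subsetneq Z$.
\end{enumerate}
\end{lem}

\begin{pf}
Let $t$ be the infimum of $\lct_x(D;B)$, where $D$ runs over the members of $\cV$ and $B$ over the basis type divisors of $V$. It is finite, since some nonzero section in $V$ vanishes at $x$. By (C) it is a minimum. This proves the first assertion and (1).

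Let $W$ be the center of $w$. It lies in the support of $B$, while $Z$ does not. Hence any irreducible component $Z'$ of $Z\cap W$ through $x$ is strictly contained in $Z$. If $Z=X$, then $Z'=W$ is a center. Otherwise, Lemma \ref{two} gives a single member of $\cV+(V,t)$ having both $Z$ and $W$ as lc centers, and $Z'$ is a center by (A).
\end{pf}

Finally, we record the form of Nadel vanishing that produces our sections.

\begin{lem}\label{nadel}
Let $L$ be a line bundle and $D$ an effective $\Q$-divisor such that $L-D$ is ample. Assume that $(X,D)$ is lc at $x$ and that $\{x\}$ is an lc center. Then $K_X+L$ has a section not vanishing at $x$. If moreover $w(D)\geq A(w)$ for a valuation $w$ whose center $W$ does not contain $x$, the section can be chosen to vanish on $W$.
\end{lem}

\begin{pf}
Let $\fc$ be the ideal of $\{x\}\cup W$, where $W=\emptyset$ if no $w$ is given. For rational numbers $0<\epsilon\ll\eta\ll1$, let $\mathcal J$ be the multiplier ideal of $(1-\epsilon)D+\eta\fc$. It is trivial on a punctured neighborhood of $x$, because $X$ is smooth and $(X,D)$ is lc there. Since $\epsilon\ll\eta$, it vanishes at $x$ and along $W$. Nadel's theorem, see Section 9.4 in \cite{Laz}, gives $H^1(X;\cO_X(K_X+L)\otimes\mathcal J)=0$. Thus every section of $K_X+L$ on the zero scheme of $\mathcal J$ extends to $X$. As $x$ is an isolated point of this scheme, we can take a section which is nonzero at $x$ and zero on the other connected components.
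\end{pf}

\section{Base points of adjoint linear systems}\label{base}

In this section, we prove Theorem \ref{first} and show that it is sharp. We start with three lemmas, which together bound the numbers $t$ produced by Lemma \ref{cut}.

Fix positive \emph{integers} $a_1,\dots,a_n$, and set $\alpha=\sum 1/a_i$. Let $U\subseteq X$ be an open set with an \'etale map $u=(u_1,\dots,u_n)\colon U\to\C^n$. For $z\in U$, consider the ideal
\[
\fq_z=\big((u_1-u_1(z))^{a_1},\dots,(u_n-u_n(z))^{a_n}\big).
\]
It has an isolated zero at $z$, and $\lct_z(0;\fq_z)=\alpha$.

\begin{defn}
The \emph{deficit} of a collection $\cV$ at $z\in U$ is
\[
b_\cV(z)=\min\{\lct_z(D;\fq_z): D\text{ is a member of }\cV\}.
\]
\end{defn}

The minimum exists by (C). It is nonnegative if $\cV$ is lc at $z$, and it is $-\infty$ otherwise. Bases do not form a complete variety, so in the next lemma we replace them by flags, as Blum and Liu do for the stability threshold in \cite{BL}.

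\begin{lem}\label{closed}
For every real number $\beta$, the set $\{z\in U: b_\cV(z)\leq\beta\}$ is Zariski closed in $U$.
\end{lem}

\begin{pf}
This set is an intersection of sets of the form $\{b_\cV<\gamma\}$ with $\gamma\in\Q_{\geq0}$, so it suffices to show that the latter are closed. Note that $b_\cV(z)<\gamma$ exactly when $(X,D+\gamma\fq_z)$ fails to be lc at $z$ for some member $D$.

Let $N_j=\dim V_j$, and let $T$ be the product of the varieties of complete flags of the $V_j$. For a point $F\in T$, with flags $F_{j,1}\subset\dots\subset F_{j,N_j}=V_j$, set
\[
\fa_j(F)=\prod_{k=1}^{N_j}\fb(F_{j,k}),
\]
where $\fb$ denotes the base ideal. For every valuation $v$ we have
\[
\max_F v(\fa_j(F))=\max_{\text{bases of }V_j}\ \sum_k v(s_k).
\]
Indeed, given a flag, any choice of $s_k\in F_{j,k}\smallsetminus F_{j,k-1}$ is a basis with $v(s_k)\geq v(\fb(F_{j,k}))$. Conversely, a basis ordered so that $v(s_1)\geq v(s_2)\geq\cdots$ spans a flag with $v(\fb(F_{j,k}))=v(s_k)$.

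Choose an integer $q>0$ which makes all the exponents integral in
\[
\fc_{F,z}=\fq_z^{\,q\gamma}\prod_j\fa_j(F)^{qt_j/(m_jN_j)}.
\]
By what we have just seen, $b_\cV(z)<\gamma$ if and only if $\lct_z(0;\fc_{F,z})<1/q$ for some $F\in T$. The ideals $\fc_{F,z}$ form an algebraic family over $T\times U$, so by (C) this inequality defines a closed subset of $T\times U$. Its image in $U$ is closed because $T$ is projective.
\end{pf}

The second lemma says that only the order of vanishing along a center matters. For the maximal ideal, an estimate of this kind is the basis of Helmke's induction in \cite{Hel}.

\begin{lem}\label{drop}
Let $(X,D)$ be lc at $z$, and let $Z$ be either $X$ or a positive dimensional lc center through $z$. Let $\fq$ be an ideal with an isolated zero at $z$. Let $G_1,\dots,G_N$ be effective divisors whose local equations at $z$ satisfy $f_i\in\fq^{k_i}+\cI_Z$. Then, for every $c\in\Q_{\geq0}$,
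\[
\lct_z\Big(D+c\sum_iG_i;\fq\Big)\leq\lct_z(D;\fq)-c\sum_ik_i.
\]
\end{lem}

\begin{pf}
Set $b=\lct_z(D;\fq)$ and $a(v)=A(v)-v(D)-b\,v(\fq)$. It is enough to find a valuation $v$ with center $\{z\}$ such that
\begin{equation}\label{wanted}
a(v)=0\quad\text{and}\quad v(f_i)\geq k_i\,v(\fq)\ \text{ for all } i.
\end{equation}
If $Z=X$, any valuation computing $b$ will do. So assume that $Z\neq X$.

Shrink $X$ to a neighborhood of $z$ on which $(X,D)$ is lc and $\fq$ vanishes only at $z$. Then $a(v)\geq0$ for all $v$. Take a log resolution $\mu\colon Y\to X$ of $D$, $\fq$ and $\cI_Z$ which extracts a divisor with center $Z$ and $a=0$. Write $\fq\cO_Y=\cO_Y(-Q)$ and $\cI_Z\cO_Y=\cO_Y(-I)$. For rational $0<\epsilon\ll\eta\ll1$, define $\Theta$ by
\[
K_Y+\Theta=\mu^*\big(K_X+(1-\epsilon)D\big)+(1-\epsilon)b\,Q+\eta I.
\]
The hypotheses of (B) hold, since $-Q$ and $-I$ are $\mu$-nef. The coefficient of a prime divisor $E$ in $\Theta$ is
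\[
1-(1-\epsilon)\,a(\ord_E)-\epsilon A(\ord_E)+\eta\ord_E(\cI_Z).
\]
It is at least one exactly when $a(\ord_E)=0$ and $\mu(E)\subseteq Z$.

Among the divisors with these two properties, one is mapped to $z$, namely a divisor computing $b$. Another is mapped onto $Z$, and so it meets $\mu^{-1}(z)$. By (B), two of these divisors, say $F$ and $E$, intersect and satisfy $\mu(F)=\{z\}$ and $\dim\mu(E)>0$.

Let $p$ be a positive integer. Let $v$ be the monomial valuation at a component of $F\cap E$, with weight $1$ on $F$ and weight $p$ on $E$. Its center is $\{z\}$, and
\[
a(v)=a(\ord_F)+p\,a(\ord_E)=0,\qquad v(\fq)=\ord_F(\fq),\qquad v(\cI_Z)\geq p.
\]
Since $v(f_i)\geq\min\{k_iv(\fq),v(\cI_Z)\}$, we obtain \eqref{wanted} for $p$ large.
\end{pf}

We now choose the linear system with which a given center will be cut.

\begin{lem}\label{space}
Let $Z$ be a subvariety of dimension $d\geq1$ with $H^d\cdot Z\geq\rho^da_1\cdots a_d$, where $\rho>0$. Let $\sigma\in H^0(X;H)$ be nonzero on $Z$, and let $\epsilon>0$. For $m$ large there is a subspace $V\subseteq H^0(X;mH)$ of dimension $N\geq2$ which restricts injectively to $Z$ and has the following properties.
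\begin{enumerate}
\item There is a filtration of $V$ such that every compatible basis gives a basis type divisor $B\geq\big(\frac1{d+1}-\epsilon\big)\dv(\sigma)$.
\item For any choice of $U$ and $u$, let $z\in Z\cap U$ be a smooth point of $Z$ at which $(u_1,\dots,u_d)|_Z$ is \'etale. Then there are a basis $s_1,\dots,s_N$ of $V$ and integers $k_i\geq0$ such that $s_i\in\fq_z^{k_i}+\cI_Z$ near $z$ and
\[
\frac1{mN}\sum_ik_i\geq\frac{\rho d}{d+1}-\epsilon.
\]
\end{enumerate}
\end{lem}

\begin{pf}
Let $R_k$ be the image of $H^0(X;kH)$ in $H^0(Z;kH)$. Its dimension is
\[
h(k)=(H^d\cdot Z)\frac{k^d}{d!}+O(k^{d-1}).
\]
Multiplication by $\sigma$ is injective on $R_k$. Let $W_0=\C$, and for $k\geq1$ choose a subspace $W_k\subseteq H^0(X;kH)$ which maps isomorphically onto a complement of $\sigma R_{k-1}$ in $R_k$. Then
\[
V=\bigoplus_{k=0}^m\sigma^{m-k}W_k
\]
maps isomorphically onto $R_m$, so that $N=h(m)$.

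For (1), filter $V$ by the subspaces $F^i=\bigoplus_{k\leq m-i}\sigma^{m-k}W_k$. The elements of $F^i$ are divisible by $\sigma^i$ on $X$, and $\dim F^i=h(m-i)$. Hence a compatible basis gives a divisor containing $\dv(\sigma)$ with coefficient at least
\[
\frac1{m\,h(m)}\sum_{i=1}^mh(m-i).
\]
This tends to $1/(d+1)$ as $m\to\infty$.

For (2), let $G^k\subseteq V$ consist of the sections lying in $\fq_z^k+\cI_Z$ near $z$. The ideal $\fq_z\cO_{Z,z}$ contains the parameter ideal generated by the $(u_i-u_i(z))^{a_i}$ with $i\leq d$. Comparing with the colength of the $k$-th power of the latter, we get
\[
\dim G^k\geq h(m)-a_1\cdots a_d\binom{k+d-1}{d}.
\]
Take a basis compatible with the $G^k$, and let $k_i$ be the largest $k$ such that $s_i\in G^k$. With $M=\lfloor\rho m\rfloor$, we have
\[
\sum_ik_i\geq\sum_{k=1}^M\dim G^k\geq M\,h(m)-a_1\cdots a_d\binom{M+d}{d+1}.
\]
The right hand side depends neither on $u$ nor on $z$. Divided by $m\,h(m)$, it tends to
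\[
\rho-\frac{a_1\cdots a_d}{H^d\cdot Z}\cdot\frac{\rho^{d+1}}{d+1}\geq\frac{\rho d}{d+1}.
\]
This proves the lemma.
\end{pf}

Let us put these lemmas together. Fix a point $x$, a section $\sigma\in H^0(X;H)$ with $\sigma(x)\neq0$, and a rational number $0<\epsilon<1/(n+1)$. Assume that there are positive numbers $\rho_1,\dots,\rho_n$ with
\begin{equation}\label{degrees}
H^d\cdot Z\geq\rho_d^{\,d}\,a_1\cdots a_d
\end{equation}
for every $d\geq1$ and every $d$-dimensional subvariety $Z$ through $x$.

\begin{defn}
A \emph{chain at $x$} consists of subvarieties
\[
X=Z_0\supsetneq Z_1\supsetneq\dots\supsetneq Z_r=\{x\},\qquad d_j=\dim Z_j,
\]
and of pairs $(V_j,t_j)$ for $0\leq j<r$, subject to two conditions. First, $V_j$ is given by Lemma \ref{space} applied to $Z_j$, $\rho_{d_j}$, $\sigma$ and $\epsilon$. Second, for $0\leq j\leq r$ the collection $\cV_j=((V_i,t_i))_{i<j}$ is lc at $x$ and has $Z_j$ as a center.
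\end{defn}

Chains exist: start with the empty collection and apply Lemma \ref{cut} at most $n$ times. Our main estimate holds for all of them.

\begin{prop}\label{total}
For every chain at $x$, we have
\[
\sum_{j=0}^{r-1}t_j\Big(\frac{\rho_{d_j}d_j}{d_j+1}-\epsilon\Big)\leq\alpha.
\]
\end{prop}

\begin{pf}
We choose the coordinates now that the chain is given. Let $u_i=\sigma_i/\sigma$, where $\sigma_1,\dots,\sigma_n$ are general sections of $H$. Since $H$ is very ample, $u$ is \'etale on a neighborhood $U$ of $x$. Moreover, for each $j<r$, the map $(u_1,\dots,u_{d_j})$ is \'etale on a dense smooth open subset $Z_j^\circ$ of $Z_j\cap U$.

Let $\lambda_j$ denote the coefficient of $t_j$ in the statement, and write $b_j=b_{\cV_j}$. We claim that
\begin{equation}\label{claim}
b_j(z)\leq\alpha-\sum_{i<j}t_i\lambda_i\qquad\text{for all }z\in Z_j\cap U.
\end{equation}
For $j=0$ both sides equal $\alpha$. Assume \eqref{claim} for some $j<r$, and let $z\in Z_j^\circ$. We first show that
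\begin{equation}\label{step}
b_{j+1}(z)\leq b_j(z)-t_j\lambda_j.
\end{equation}

If $\cV_j$ is not lc at $z$, both sides are $-\infty$. Otherwise, take a member of $\cV_j$ and a valuation which compute $b_j(z)$. If $j>0$, take also a member and a valuation which exhibit $Z_j$ as a center. Since all members are lc at $z$, Lemma \ref{two} gives a single member $D$ such that $\lct_z(D;\fq_z)=b_j(z)$ and, for $j>0$, such that $Z_j$ is an lc center of $(X,D)$. Let $B$ be the basis type divisor of $V_j$ given by Lemma \ref{space}(2) at the point $z$. By Lemma \ref{drop},
\[
\lct_z(D+t_jB;\fq_z)\leq b_j(z)-t_j\lambda_j.
\]
As $D+t_jB$ is a member of $\cV_{j+1}$, this proves \eqref{step}.

We now know that $b_{j+1}\leq\alpha-\sum_{i\leq j}t_i\lambda_i$ on $Z_j^\circ$. By Lemma \ref{closed}, the same bound holds on all of $Z_j\cap U$, and in particular on $Z_{j+1}\cap U$. This proves \eqref{claim}. Finally, $\cV_r$ is lc at $x$, so that $b_r(x)\geq0$. The proposition follows from \eqref{claim} with $j=r$ and $z=x$.
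\end{pf}

We can now construct a divisor having $\{x\}$ as an lc center, at the optimal cost.

\begin{thm}\label{center}
Let $L$ be an ample $\Q$-divisor on $X$, and let $x\in X$. Let $a_1,\dots,a_n$ be positive real numbers with $\sum1/a_i<1$. Assume that $L^d\cdot Z\geq a_1\cdots a_d$ for every $d\geq1$ and every $d$-dimensional subvariety $Z$ through $x$. Then there is an effective $\Q$-divisor $D\sim_\Q tL$, with $t<1$, such that $(X,D)$ is lc at $x$ and $\{x\}$ is an lc center.
\end{thm}

\begin{pf}
Decreasing the $a_i$ slightly, we may assume that they are rational. Choose a positive integer $k$ such that $H=kL$ is very ample and the $ka_i$ are integers. We apply the preceding results to $H$ and the integers $ka_i$. Thus $\alpha<1/k$, and \eqref{degrees} holds with $\rho_d=1$.

Take a chain at $x$. Let $v$ be a valuation which exhibits $\{x\}$ as a center of $\cV_r$. In each $V_j$, choose a basis compatible both with $v$ and with the filtration of Lemma \ref{space}(1). Let $D'$ be the resulting member of $\cV_r$. It is lc at $x$, and by \eqref{maximal} it satisfies $v(D')\geq A(v)$. Hence $\{x\}$ is an lc center of $(X,D')$. Moreover, the divisor
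\[
D=D'-\sum_jt_j\Big(\frac1{d_j+1}-\epsilon\Big)\dv(\sigma)
\]
is effective, and it agrees with $D'$ near $x$ because $\sigma(x)\neq0$.

We have $D\sim_\Q\tau H$, with $\tau=\sum_jt_j\big(\frac{d_j}{d_j+1}+\epsilon\big)$. Since $d_j/(d_j+1)\geq1/2$, Proposition \ref{total} gives
\[
\tau\leq\frac{1+2\epsilon}{1-2\epsilon}\sum_jt_j\Big(\frac{d_j}{d_j+1}-\epsilon\Big)\leq\frac{1+2\epsilon}{1-2\epsilon}\,\alpha.
\]
If $\epsilon$ was chosen small enough, then $t=k\tau<1$.
\end{pf}

\begin{proof}[Proof of Theorem \ref{first}]
The line bundle $L$ is nef and big, and it has positive degree on every positive dimensional subvariety through $x$. By Nakamaye's theorem, see Theorem 10.3.5 in \cite{Laz}, the augmented base locus of $L$ is the union of the positive dimensional subvarieties on which $L$ has degree zero. We can therefore write $L\sim_\Q P+E$, with $P$ an ample $\Q$-divisor and $E$ an effective $\Q$-divisor not passing through $x$.

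For a small rational $\delta>0$, the $\Q$-divisor $L_\delta=(1-\delta)L+\delta P$ is ample, and
\[
L_\delta^d\cdot Z\geq(1-\delta)^d\,L^d\cdot Z
\]
for every $d$-dimensional subvariety $Z$. Theorem \ref{center} then applies to $L_\delta$ and the numbers $(1-\delta)a_i$. Let $D\sim_\Q tL_\delta$ be the divisor it provides. Since $L-(D+\delta E)\sim_\Q(1-t)L_\delta$ is ample, we conclude by applying Lemma \ref{nadel} to $D+\delta E$.
\end{proof}

By increasing $a_n$ slightly, one gets a statement closer in form to Reider's.

\begin{cor}\label{unit}
Let $L$ be a nef line bundle on $X$, and let $a_1,\dots,a_n$ be positive numbers with $\sum1/a_i=1$. Assume that $L^n>a_1\cdots a_n$, and that $L^d\cdot Z\geq a_1\cdots a_d$ for every subvariety $Z$ through $x$ of dimension $0<d<n$. Then $x$ is not a base point of $|K_X+L|$.
\end{cor}

\begin{rems}
{\bf (1)} The choice $a_1=\dots=a_n=n$ in Corollary \ref{unit} gives the local numerical form of Fujita's freeness conjecture, see \cite{Hel} and Section 5 in \cite{Kol}. Every other decomposition of $1$ into $n$ unit fractions gives another criterion. For threefolds, $(3,3,3)$ is Kawamata's theorem \cite{Kaw}, while $(2,3,6)$ asks for $L\cdot C\geq2$, $L^2\cdot S\geq6$ and $L^3>36$.\\
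{\bf (2)} Suppose that $L$ is nef and that $L^d\cdot Z\geq d!$ for every $d$-dimensional subvariety $Z$ and every $d$. Taking $a_d=md$, we see that $K_X+mL$ is globally generated as soon as $m>1+\frac12+\dots+\frac1n$.
\end{rems}

It remains to see that the condition on the $a_i$ cannot be relaxed. For nondecreasing sequences of integers, it is necessary as well as sufficient.

\begin{prop}\label{sharp}
Let $a_1\leq\dots\leq a_n$ be positive integers. The degree bounds of Theorem \ref{first} imply that $x$ is not a base point of $|K_X+L|$, for all $X$, $L$ and $x$ as in that theorem, if and only if $\sum1/a_i<1$.
\end{prop}

\begin{pf}
We need only give an example when $\sum1/a_i\geq1$. Let $\Pi\subset\mathbb R^n$ be the lattice simplex with vertices $0,a_1e_1,\dots,a_ne_n$. In the polarized toric variety of $\Pi$, the affine chart of the vertex $0$ is $\C^n$. Let $X$ be a projective toric resolution which is an isomorphism over this chart. Let $x$ be the origin of the chart, and let $L$ be the pull-back of the polarization. The space $H^0(X;K_X+L)$ is spanned by the interior lattice points of $\Pi$. Such a point $p$ would satisfy $p_i\geq1$ and $\sum p_i/a_i<1$, so that $|K_X+L|=\emptyset$.

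Now let $Z$ be a $d$-dimensional subvariety through $x$. The closure of its torus orbit in the Chow variety contains a fixed point. This is an invariant effective cycle, numerically equivalent to $Z$, whose support contains $x$. One of its components is therefore the closure of a coordinate subspace $\C^J$ with $|J|=d$. The degree of $L$ on that component is $\prod_{i\in J}a_i$. Since $L$ is nef, we get $L^d\cdot Z\geq a_1\cdots a_d$.
\end{pf}

\section{Separation of two points}\label{points}

In this section, we prove Theorem \ref{second}. Our bases must now be compatible with a valuation at each of the two points, so we can no longer remove a multiple of $\dv(\sigma)$ at the end. This accounts for the factor $(1+1/d)^d$.

We keep the notation of Section \ref{base}. Let $x\neq y$ be points at which $\sigma$ does not vanish, and assume \eqref{degrees} for all subvarieties through $x$ or $y$.

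\begin{prop}\label{twochain}
After possibly interchanging $x$ and $y$, there is a chain at $x$ such that $\cV_r$ has a center which contains $y$ but not $x$.
\end{prop}

\begin{pf}
We build the chain step by step. Suppose that $\cV_j$ is lc at both points and that its center $Z_j$ contains both, as is the case for $j=0$. Choose $V_j$ by Lemma \ref{space}, and let $t(x)$ and $t(y)$ be the numbers given by Lemma \ref{cut} at the two points. We may assume that $t(x)\geq t(y)$. Set $t_j=t(x)$. Then $\cV_{j+1}$ is lc at $x$, and it has a center $Z'$ with $x\in Z'\subsetneq Z_j$. There are three cases.

First, suppose that $t(x)>t(y)$. The valuation $w$ of Lemma \ref{cut}(1), taken at the point $y$, satisfies $w(D)>A(w)$ for some member $D$ of $\cV_{j+1}$. Its center contains $y$, and it cannot contain $x$ since $\cV_{j+1}$ is lc there. We set $Z_{j+1}=Z'$.

Second, suppose that $t(x)=t(y)$ and $y\notin Z'$. Then $\cV_{j+1}$ is also lc at $y$, and by Lemma \ref{cut} it has a center $Z''$ with $y\in Z''\subsetneq Z_j$. We set $Z_{j+1}=Z''$ and interchange $x$ and $y$. The center $Z'$ now contains $y$ but not $x$.

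In both of these cases we complete the chain at $x$ by means of Lemma \ref{cut}. Centers persist when a collection is enlarged, so we are done.

Third, suppose that $t(x)=t(y)$ and $y\in Z'$. We set $Z_{j+1}=Z'$ and repeat the construction. The dimension drops each time, and a subvariety containing both points has positive dimension. Hence one of the first two cases must eventually occur.
\end{pf}

This gives the analogue of Theorem \ref{center} for two points.

\begin{thm}\label{twocenters}
Let $L$ be an ample $\Q$-divisor satisfying the numerical hypotheses of Theorem \ref{second}. After possibly interchanging $x$ and $y$, there is an effective $\Q$-divisor $D\sim_\Q tL$, with $t<1$, such that:
\begin{enumerate}
\item $(X,D)$ is lc at $x$ and $\{x\}$ is an lc center;
\item $w(D)\geq A(w)$ for a valuation $w$ whose center contains $y$ but not $x$.
\end{enumerate}
\end{thm}

\begin{pf}
Pass to $H=kL$ and the integers $ka_i$ as in the proof of Theorem \ref{center}. Then $\alpha<1/k$, and \eqref{degrees} holds with $\rho_d=1+1/d$. Take a chain as in Proposition \ref{twochain}. By Lemma \ref{two}, a single member $D$ of $\cV_r$ has both properties. We have $D\sim_\Q(\sum t_j)H$. Since $\rho_dd/(d+1)=1$, Proposition \ref{total} gives $\sum t_j\leq\alpha/(1-\epsilon)$, and this is less than $1/k$ when $\epsilon$ is small.
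\end{pf}

\begin{proof}[Proof of Theorem \ref{second}]
By Theorem \ref{first}, neither point is a base point. Write $L\sim_\Q P+E$ as in the proof of that theorem, now with $E$ avoiding both $x$ and $y$. Apply Theorem \ref{twocenters} to $L_\delta$, and then Lemma \ref{nadel} to $D+\delta E$. We obtain a section of $K_X+L$ which vanishes at one of the two points and not at the other.
\end{proof}

\begin{rem}
The factor $(1+1/d)^d$ in Theorem \ref{second} lies between $2$ and $e$. The line bundle $\cO_{\pp^1}(2)$ shows that the value $2$ is optimal for $d=1$. We do not know whether the factor can be lowered to $2$ for every $d$. Nor does our argument apply to infinitely near points, so it does not give very ampleness.
\end{rem}

\end{document}
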